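\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Claim}{Claim}[Theorem]
\numberwithin{equation}{section}

\begin{document}

\title[Generalized Lehmer conjecture]
{Generalized Lehmer conjecture for elliptic curves over function fields
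and its proof away from one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a function field of characteristic zero, and let $\Gamma_0$ be a finitely generated group of points of $E$. R\'emond's generalization of Lehmer's conjecture predicts that a point with no multiple in $\Gamma_0$ has height at least $c/D$, where $D$ is its degree over the field generated by the division points of $\Gamma_0$. We prove this inequality, in every rank and every degree, over the field generated by the division points of order prime to $p$, for any sufficiently large prime $p$. The exponent of $D$ is optimal. The proof combines an extrapolation at a supersingular place of the reduction modulo $p$ with a tropical estimate for the vertical components that a divisor acquires under this reduction.
\end{abstract}

\maketitle

\section*{Introduction}

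\subsection{Motivation and statements}

Let $k$ be an algebraically closed field and let $K$ be the function field of a smooth projective curve $B$ over $k$. The geometric Bogomolov conjecture, in the form given by Yamaki \cite{yamaki}, describes the subvarieties of an abelian variety over $\Kb$ on which small points are dense. Gubler \cite{gubler} had treated the totally degenerate case. The conjecture is now a theorem of Gao--Habegger \cite{GH}, Cantat--Gao--Habegger--Xie \cite{CGHX} and Xie--Yuan \cite{XY}. A uniform version in all characteristics is due to Lin--Lu--Yap \cite{LLY}.

For a single point, these theorems only decide whether the height is zero. How small a positive height can be is Lehmer's problem. Let $E$ be a non-isotrivial elliptic curve over $K$ with N\'eron--Tate height $\hh$. Lehmer's conjecture asks for a constant $c>0$ with
\[
\hh(P)\geq c\,[K(P):K]^{-1}
\]
for all non-torsion $P\in E(\Kb)$. Following the method of \cite{HS}, Silverman proved a bound with exponent $2$.\footnote{The exponent $1$ is announced in the early preprint \cite{pacheco}, but it is stated as a conjecture in \cite{silverman}. We make no use of \cite{pacheco}.}

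\begin{Theorem}[\cite{silverman}]
Suppose that the characteristic of $k$ is not $2$ or $3$. There is a constant $c>0$ such that $\hh(P)\geq c\,[K(P):K]^{-2}$ for all non-torsion $P\in E(\Kb)$.
\end{Theorem}

R\'emond \cite{remond} proposed a much stronger conjecture, in which $K$ is replaced by an infinite extension that already contains many small points. For a finitely generated subgroup $\Gamma_0\subset E(\Kb)$, we put
\[
\Gamma:=\{P\in E(\Kb)\mid NP\in\Gamma_0\text{ for some }N\geq 1\}.
\]
R\'emond works over number fields. For elliptic curves over function fields, the strong form of his conjecture reads as follows.

\begin{Conjecture}[Generalized Lehmer conjecture]\label{GLC}
Put $L:=K(\Gamma)$. There is a constant $c>0$ such that $\hh(P)\geq c\,[L(P):L]^{-1}$ for all $P\in E(\Kb)\setminus\Gamma$.
\end{Conjecture}

Thus division should be the only source of points that are smaller than their degree over $L$ allows. In rank zero this is the relative Lehmer problem, studied for the multiplicative group by Amoroso and Zannier \cite{AZ}. In positive rank, the results over number fields that we know concern special groups and points of $L$ itself; see for instance \cite{amoroso}. The Lang--Silverman bounds of Looper--Yap \cite{LY} and Gao--Gu \cite{GG} do not give Conjecture~\ref{GLC}, because their constants depend on the base curve, which varies here in an infinite tower.

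We prove the conjecture when the denominators avoid one prime. For a prime number $p$, we put
\[
\Gamma^{(p)}:=\{P\in E(\Kb)\mid NP\in\Gamma_0\text{ for some $N$ prime to $p$}\}.
\]

\begin{Theorem}[cf.\ Theorem~\ref{main}]\label{mainint}
Suppose that $k$ has characteristic zero. For all but finitely many primes $p$, there is a constant $c=c(E/K,\Gamma_0,p)>0$ such that, with $L:=K(\Gamma^{(p)})$,
\[
\hh(P)\geq\frac{c}{[L(P):L]}\qquad\text{for all }P\in E(\Kb)\setminus\Gamma .
\]
\end{Theorem}

The exponent cannot be improved. Indeed, if $R\notin\Gamma$ is fixed and $nP=R$, then $\hh(P)=\hh(R)/n^2$ and $[L(P):L]=O(n^2)$.

The theorem applies to every division tower that involves only finitely many primes, and in particular to the $\ell$-adic Kummer towers. Its case $\Gamma_0=0$ contains Lehmer's conjecture for $E$ (cf.\ Corollary~\ref{cor}).

\subsection{Ideas}

Dobrowolski \cite{dobrowolski} compares a number $\alpha$ with $\alpha^p$, whose conjugates are congruent to those of $\alpha$ modulo $p$. At a supersingular place of an elliptic curve, a power of Frobenius is multiplication by an integer, and so the same comparison is available without complex multiplication. Habegger \cite{habegger} used such places for torsion fields. Mello \cite{mello} recently used them to obtain the exponent $1+o(1)$ over number fields. He observed that the congruence improves when both points are multiplied by a power of $p$. We use both ideas.

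A function field of characteristic zero has no supersingular place, so we reduce the constants modulo $p$. The reduced curve does have one. To absorb the infinite extension $L$, we consider the point $(Q_1,\dots,Q_r,P)$ of $E^{r+1}$, where the $Q_i$ are $N$-th division points of generators of $\Gamma_0$. If $P$ is too small, the congruence forces several Frobenius transforms of this point to satisfy the same equations of low degree. We then compare Hilbert functions, in the manner of Amoroso and Viada \cite{AV}, and obtain a subvariety invariant under Frobenius. As in the proof of the Manin--Mumford conjecture by Pink and R\"ossler \cite{PR}, it must be torsion. We deduce this from Gubler's theorem.

The outcome is that \emph{every reduction} of $P$ lies in the reduction of $\Gamma$. This is not yet a contradiction, since $p$ is fixed while $P$ varies. Let $Z$ be the divisor of conjugates of $P$. We lift the reduction of $Z$ to a divisor $W$ supported in $\Gamma$, and we try to show that $Z\cdot W<0$. The horizontal parts of the two reductions do meet negatively. However, the reductions also have vertical components in the singular fibers, and these could restore the sign. We bound them by a convexity argument on the tropical circles (Proposition~\ref{vertical}). That gives the contradiction.

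\subsection{Further argument}

We do not prove Conjecture~\ref{GLC} in full. When $p$ divides the level, the division cover has many components modulo $p$, and the argument of \S~\ref{conclusions} breaks down. Our constant depends on $p$, so that we cannot let $p$ vary with the level.

\subsection{Organization}

In \S~\ref{hilbert} we collect estimates for Hilbert functions. In \S~\ref{division} we recall the Kummer theory of $\Gamma$. In \S~\ref{preliminaries} we study intersection numbers on elliptic surfaces and prove the estimate for vertical components. The argument in characteristic $p$ occupies \S~\ref{charp}, and the main theorem is proved in \S~\ref{conclusions}.

\subsection{Conventions and terminology}

A \emph{place} $w$ of $\Kb$ is an additive valuation that restricts to the order function of a point of $B$. If a function $f$ of $w$ factors through the places $v$ of a finite extension $F$, we put
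\[
\int f:=\frac{1}{[F:K]}\sum_v e_v f(v),
\]
where $e_v$ is the ramification index.

Suppose that $E$ is semistable. We put $n_w:=\max\{0,-w(j(E))\}$ and $\chi:=\frac1{12}\int n_w>0$. Let $\mathbf B$ be the $1$-periodic function equal to $x^2-x+\frac16$ on $[0,1]$. The normalized N\'eron function is
\begin{equation}\label{neron}
\lambda_w(z)=i_w(z)+\tfrac12 n_w\mathbf B(\beta_w(z)).
\end{equation}
Here $i_w(z)\geq0$ is the local intersection number with the zero section $O$, and, for $n_w>0$, the map $\beta_w:E(\Kb)\to\RR/\ZZ$ is the tropicalization (cf.\ \cite[Chapter VI]{ATAEC}). We normalize $\hh$ by $\hh(z)=\int\lambda_w(z)$ for $z\neq0$.

Let $Z$ be an effective divisor on $E$ over an algebraic extension of $K$. A sum over $x\in Z$ runs over the geometric points of $Z$ with their multiplicities. We put $\hh(Z):=\sum_{x\in Z}\hh(x)$.

\section{Hilbert functions on abelian varieties}\label{hilbert}

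Let $A$ be an abelian variety of dimension $n$ over an infinite field $F$, and let $\LL$ be a very ample line bundle on $A$. For a closed subscheme $V$, let $I_m(V)\subset H^0(A,\LL^m)$ be the space of sections vanishing on $V$, and let $H(V;m)$ be its codimension.

In projective space, (2) and (3) below are due to Chardin \cite{chardin} and Chardin--Philippon \cite{CP}. We give proofs, because $F$ will be imperfect and the estimates must be independent of $\LL$.

\begin{Lemma}\label{hilb}
\begin{enumerate}
\item For $b\geq a\geq n+1$, we have
\[
H(V;b)\leq(n+1)^{b-a}H(V;a).
\]
\item If $V$ is integral of dimension $d$, then $H(V;b)\leq\binom{b+d}{d}\deg_{\LL}V$.
\item Let $V$ be a reduced union of $d$-dimensional irreducible components of the common zero set of some sections of $\LL^m$. Then, for $b\geq nm+1$,
\[
H(V;b)\geq\binom{b-nm-1+d}{d}\deg_{\LL}V .
\]
\end{enumerate}
\end{Lemma}

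\begin{proof}
Positive powers of $\LL$ have no higher cohomology.

(1) Choose sections $s_0,\dots,s_n$ of $\LL$ with no common zero. Their Koszul complex shows that $H^0(\LL^b)=\sum_i s_iH^0(\LL^{b-1})$ for $b\geq n+2$. The assertion follows by induction on $b$.

(2) We prove the same bound for $h^0(V,\LL^b)$. It is clear for $d=0$. For $d\geq1$, the generic hyperplane section $V'$ is an integral scheme over a purely transcendental extension of $F$. Since $h^0(V,\LL^{-1})=0$, we have $h^0(V,\LL^b)\leq\sum_{i=0}^b h^0(V',\LL^i)$. We conclude by induction on $d$.

(3) Take $n-d$ general linear combinations $G_1,\dots,G_{n-d}$ of the given sections. The components of $V$ are components of their zero set. Choose sections $s_0,\dots,s_d$ of $\LL$ with no common zero on $V$. They define a finite map $V\to\PP^d$ of degree $\deg_{\LL}V$. Its fiber $V_0$ over a general rational point is cut out on $V$ by $d$ linear forms in the $s_i$. These forms and the $G_i$ are $n$ sections for which the points of $V_0$ are isolated zeros.

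Twist their Koszul complex by $\LL^{nm+1}$. All its terms are acyclic, so $H^0(\LL^{nm+1})$ surjects onto its hypercohomology in degree zero. Near the isolated zeros the complex resolves the structure sheaf of the zero scheme, and this part is a direct summand in the derived category. Hence $H^0(\LL^{nm+1})$ surjects onto $H^0(V_0,\LL^{nm+1})$. Sections lifting a basis are linearly independent on $V$ over $F[s_0,\dots,s_d]$, which gives the assertion.
\end{proof}

\section{Division points}\label{division}

In this section $k$ has characteristic zero, and $\Gamma_0$ is a torsion-free subgroup of $E(K)$. The following consequence of Kummer theory is standard.

\begin{Lemma}\label{kummer}
There is a constant $c>0$ such that $[K(R):K]\geq cN^2$ for every $R\in\Gamma$, where $N$ is the order of $R$ in $\Gamma/\Gamma_0$.
\end{Lemma}

\begin{proof}
We may assume $k=\CC$. The monodromy of the periods of $E$ and of the logarithms of $\Gamma_0$ is a finitely generated subgroup $\Pi$ of $G(\ZZ)$, where
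\[
G:=\Hom(\Gamma_0,\mathbb G_a^2)\rtimes\SL_2 .
\]
Its image in $\SL_2(\ZZ)$ has finite index, since $j(E)$ is not constant.

Suppose that $\Pi$ is not Zariski dense. Its closure then meets the vector group in a proper subrepresentation, on which evaluation at some $R_0\in\Gamma_0\setminus\{0\}$ vanishes. The cocycle of $R_0$ therefore comes from the algebraic group $\SL_2$, and it is a coboundary over $\QQ$. Thus a multiple of $R_0$ has a single-valued logarithm and is infinitely divisible in $E(K)$. This contradicts the finite generation of $E(K)$.

The group $G(\CC)$ is connected and simply connected. By the strong approximation theorem \cite[Theorem 5.4]{nori}, a finitely generated Zariski dense subgroup of $G(\ZZ)$ then has open closure in $G(\hat\ZZ)$. So it suffices to bound the orbit of $R$ under $G(\hat\ZZ)$.

The logarithms give a splitting $\Gamma/\Gamma_0=(\Gamma_0\otimes\QQ/\ZZ)\oplus E_{\mathrm{tors}}$. Let $l^a$ be a prime power exactly dividing $N$. If $l^a$ divides the order of the first component of $R$, the vector group moves $R$ by all of $E[l^a]$. Otherwise $l^a$ divides the order of the second component, and the orbit under $\SL_2(\ZZ_l)$ has $l^{2a}(1-l^{-2})$ elements. Hence the whole orbit has at least $N^2/\zeta(2)$ elements.
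\end{proof}

\section{Preliminaries on elliptic surfaces}\label{preliminaries}

In this section the characteristic is arbitrary, and $E$ is semistable and non-isotrivial.

\subsection{Intersection numbers}

For $z\in E(\Kb)$, we put
\[
\iota(z):=\hh(z)-\tfrac12\int n_w\mathbf B(\beta_w(z)).
\]
This function is even and invariant under $\Aut(\Kb/K)$. By (\ref{neron}),
\begin{equation}\label{iota1}
\iota(0)=-\chi,\qquad 0\leq\iota(z)\leq\hh(z)+\chi/2\quad(z\neq0).
\end{equation}
The identity $m\sum_{mx=y}\mathbf B(x)=\mathbf B(y)$ on $\RR/\ZZ$ gives
\begin{equation}\label{iota2}
\sum_{x\in[m]^*(z)}\iota(x)=\iota(z)
\end{equation}
for every $m\geq1$, whether or not $m$ is prime to the characteristic.

Let $F/K$ be a finite extension and let $X_F$ be the minimal regular model of $E_F$. \emph{We divide all intersection numbers on $X_F$ by $[F:K]$.} Let $\varepsilon_F$ be the number of singular fibers, divided by $[F:K]$. We identify a divisor on $E_F$ with its closure in $X_F$.

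Number the components $\Theta_i$ ($i\in\ZZ/m$) of a fiber of type $I_m$ cyclically, so that $\Theta_0$ meets $O$. We put
\[
\Lambda:=O+\sum_{\text{singular fibers}}\ \sum_{i\in\ZZ/m}\frac m2\,\mathbf B\Bigl(\frac im\Bigr)\Theta_i .
\]
A direct computation shows that $\Lambda$ has degree $1/m$ on each $\Theta_i$, that $\Lambda\cdot x=\hh(x)$ for each section $x$, and that $\Lambda^2\geq0$.

\begin{Lemma}\label{inter}
For effective divisors $Z$ and $W$ on $E_F$, we have
\[
\Bigl|Z\cdot W-\sum_{x\in Z,\ y\in W}\iota(x-y)\Bigr|\leq\varepsilon_F\deg Z\deg W
\]
and $|\Lambda\cdot Z-\hh(Z)|\leq\varepsilon_F\deg Z$.
\end{Lemma}

\begin{proof}
For sections we have $x\cdot y=\iota(x-y)$, also when $x=y$. Take a finite extension $F'/F$ over which $Z$ and $W$ split, and let $f:X_{F'}\to X_F$ be the natural morphism. At a place of ramification index $e$, it contracts chains of $e-1$ curves to the nodes.

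We have $f^*Z=\sum_{x\in Z}(x+c_x)$, where $c_x$ is supported on these chains and $x+c_x$ is orthogonal to them. The coefficients of $c_x$ lie in $[0,e/4]$, and $(x+c_x)\cdot(y+c_y)=x\cdot y+c_x\cdot y$. Summing over the places gives the first estimate.

Along each chain, the coefficients of $f^*\Lambda$ interpolate linearly those of the divisor $\Lambda$ of $X_{F'}$. They differ from the latter by at most $e/8$. This gives the second estimate.
\end{proof}

For a divisor $Z$ on $X_F$ of degree $D$ on the fibers, we define its \emph{energy} by
\[
\En(Z):=-(Z-D\Lambda)^2 .
\]
By the Hodge index theorem, the intersection form is negative semi-definite on the divisors of degree zero on the fibers. Hence $\En(Z)\geq0$, and every vertical divisor $V$ satisfies
\begin{equation}\label{CS}
V\cdot Z\leq D\,(\Lambda\cdot V)+\sqrt{-V^2\,\En(Z)} .
\end{equation}
Suppose that $Z$ is an effective divisor on $E_F$ whose geometric points are distinct. Then $Z^2\geq-\chi D-\varepsilon_FD^2$ by (\ref{iota1}) and Lemma~\ref{inter}, so that
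\begin{equation}\label{disc}
\En(Z)\leq D\bigl(2\hh(Z)+\chi\bigr)+3\varepsilon_FD^2 .
\end{equation}
This is a form of the discriminant inequality used in \cite{HS}.

\subsection{Vertical components}

The next proposition shows that an effective vertical divisor of small $\Lambda$-degree has small self-intersection, provided that it is the difference of two divisors which are nef on the fibers.

\begin{Proposition}\label{vertical}
Let $Z$ be a divisor on $X_F$ of degree $D>0$ on the fibers, and let $V$ be an effective vertical divisor. Suppose that $Z$ and $Z-V$ have non-negative degree on every component of every fiber. Then, for every $\theta\geq192$,
\[
-V^2\leq4\theta D\,(\Lambda\cdot V)+\frac{24}{\theta}\,\En(Z).
\]
\end{Proposition}

\begin{proof}
The inequality is homogeneous, so we use ordinary intersection numbers in this proof. Choose a vertical $\QQ$-divisor $V'$ such that $Z-D\Lambda-V'$ is orthogonal to all vertical curves. Then $-V'^2\leq\En(Z)$. It therefore suffices to prove the inequality on each fiber, with $-V'^2$ in place of $\En(Z)$. For a smooth fiber it is trivial.

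On a fiber of type $I_m$, write $V=\sum\delta_i\Theta_i$ and $V'=\sum\phi_i\Theta_i$. We put
\[
d:=D/m,\qquad u_i:=\delta_{i+1}-\delta_i,\qquad f_i:=\phi_i-\phi_{i+1},\qquad g:=f+u .
\]
With the Euclidean norm, we have
\[
-V^2=\|u\|^2,\qquad -V'^2=\|f\|^2,\qquad D\,(\Lambda\cdot V)=d\sum_i\delta_i .
\]
The hypothesis says that $f_i-f_{i-1}\leq d$ and $g_i-g_{i-1}\leq d$.

We regularize $g$ by setting $g^*_i:=\max_{t\geq0}(g_{i-t}-\theta dt)$. Let us show that
\begin{equation}\label{reg}
\|g^*-g\|^2\leq12\,\theta^{-1}\|g\|^2 .
\end{equation}
We have $g^*=g$ where $g$ is maximal. Let $a<b$ be consecutive indices at which $g^*=g$, with $b>a+1$, and put $J:=g_a-\min_{a<i<b}g_i$. For $a<i<b$, we have $g_i<g_i^*=g_a-\theta d(i-a)$. So there are at most $J/(\theta d)$ such indices, and $g_i^*-g_i\leq J$ for each of them. This interval thus contributes at most $J^3/(\theta d)$ to the left-hand side of (\ref{reg}).

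Since $(x-y)^3\leq4(x^3-y^3)$ for $x\geq y$, the sum of the numbers $J^3$ is at most four times the total decrease of $g_i^3$ around the circle. The total decrease equals the total increase. The latter is at most $3d\|g\|^2$, because $g_i-g_{i-1}\leq d$. This proves (\ref{reg}).

The increments of $g^*-f$ are at least $-(\theta+1)d$, and $\delta_i\geq0$. Summation by parts gives
\[
\langle u,g^*-f\rangle\leq(\theta+1)\,d\sum_i\delta_i .
\]
Since $u=(g^*-f)+(g-g^*)$, we obtain from (\ref{reg}) that
\[
\|u\|^2\leq(\theta+1)\,d\sum_i\delta_i+\sqrt{12/\theta}\;\|u\|\,(\|f\|+\|u\|).
\]
For $\theta\geq192$, the last term is at most $\frac12\|u\|^2+12\,\theta^{-1}\|f\|^2$. The assertion follows.
\end{proof}

\section{Small points in positive characteristic}\label{charp}

Let $p$ be an odd prime and let $K_0$ be the function field of a curve over a finite field $\FF_q$ of characteristic $p$. Let $E$ be a semistable elliptic curve over $K_0$ with $j(E)\notin K_0^p$. Let $\Gamma_0$ be generated by independent points $P_1,\dots,P_r\in E(K_0)$.

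For an algebraically closed field $k\supset\FF_q$, we put $K:=kK_0$ and $L:=K(\Gamma^{(p)})$. \emph{All constants in this section depend only on $E/K_0$ and $P_1,\dots,P_r$, and not on $k$.} Our goal is the following statement.

\begin{Proposition}\label{pmain}
There are constants $\epsilon,C>0$ with the following property. Let $P\in E(\Kb)$ and put $D:=[L(P):L]$. If $D\hh(P)\leq\epsilon$, then there is an integer $m\geq0$ such that
\[
p^mP\in\Gamma^{(p)}\qquad\text{and}\qquad p^{2m}\leq CD .
\]
\end{Proposition}

We will use Gubler's case of the geometric Bogomolov conjecture.

\begin{Theorem}[Theorem 1.1 of \cite{gubler}]\label{gubler}
Let $A$ be an abelian variety over $K$ that is totally degenerate at some place. Let $Y$ be an irreducible subvariety of $A_{\Kb}$. If for every $\eta>0$ the points of canonical height at most $\eta$ are dense in $Y$, then $Y$ is a translate of an abelian subvariety by a torsion point.
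\end{Theorem}

\subsection{A supersingular place}\label{ss}

We may replace $K_0$ by a finite separable extension. So we assume that $\Aut(\Kb/K)$ acts trivially on $E[p](\Kb)$. Since $j(E)$ is not constant, $E$ has good supersingular reduction at some point $s$. After enlarging $q$, we may assume that $s$ is rational over $\FF_q$, that $q=\ell^2$ for a power $\ell$ of $p$, and that the Frobenius of $E_s/\FF_q$ is $[\ell]$. Let $t\in K_0$ be a uniformizer at $s$.

Let $w$ be a place above $s$. It embeds $\Kb$ in the algebraic closure of $k((t))$, and it embeds $L$ in $k((t))$. The function $\lambda_w$ is the valuation of the parameter $u$ on the formal group, and it is zero outside the formal group. The series $[p](u)$ is a series in $u^p$, and modulo $t$ it is a unit times $u^{p^2}$. Hence
\begin{equation}\label{formal}
\lambda_w(pz)\geq\min\{1+p\lambda_w(z),\ p^2\lambda_w(z)\} .
\end{equation}

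Let $\zeta$ be a point of order $p^i>1$. It lies in the formal group, and
\begin{equation}\label{ptors}
p^{-2i}\leq\lambda_w(\zeta)\leq C_0\,p^{-2i}
\end{equation}
for a constant $C_0\geq1$. The lower bound holds because $[p^i](u)$ is a unit times $u^{p^{2i}}$ modulo $t$. For the upper bound, (\ref{formal}) gives $\lambda_w(z)\leq\lambda_w(pz)/p$ in general, and $\lambda_w(z)\leq\lambda_w(pz)/p^2$ as soon as $\lambda_w(pz)\leq1$.

Let $\sigma_w$ be an extension to the algebraic closure of the automorphism $\sum a_it^i\mapsto\sum a_i^qt^i$ of $k((t))$. It fixes $K_0$, and it preserves $K$, $\Kb$, $\Gamma^{(p)}$ and $\hh$. For every $z\in E(\Kb)$,
\begin{equation}\label{samered}
\text{$z$ and $\psi_w(z):=\sigma_w^{-1}(\ell z)$ have the same reduction at $w$.}
\end{equation}

Let $K_\infty$ be the extension of $K$ generated by the torsion of order prime to $p$. By (\ref{samered}), $\sigma_w$ acts on this torsion as $[\ell]$. So its restriction $\sigma$ to $K_\infty$ does not depend on $w$.

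We put $n:=r+1$ and $A:=E^n$, regarded over $K_\infty$. For a closed subset $Y\subset A$, we put
\[
\Psi(Y):=\sigma^{-1}([\ell]Y).
\]
On geometric points, $\Psi$ is given by $\psi_w$, for any $w$ above $s$.

\subsection{Reduction to rigid points}

We call $P$ \emph{rigid} if no two distinct conjugates of $P$ over $L$ differ by a point of $p$-power order.

\begin{Lemma}\label{descent}
If $P$ is not rigid, then $[L(pP):L]\leq p^{-2}[L(P):L]$.
\end{Lemma}

\begin{proof}
Take $\tau\in\Aut(\Kb/L)$ such that $\xi:=\tau P-P$ is non-zero and of $p$-power order. The automorphism $\tau$ acts on $E[p^\infty](\Kb)$ by some $a\in1+p\ZZ_p$, and
\[
\tau^iP-P=(1+a+\dots+a^{i-1})\xi .
\]
Since $p$ is odd, this coefficient has the same $p$-adic valuation as $i$. Hence the set of conjugates of $P$ is stable under translation by $E[p](\Kb)$. So the separable degree is divided by $p$ when we pass from $P$ to $pP$.

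The non-zero points of $E[p](\Kb)$ are inseparable over $K$, because $j(E)$ is not a $p$-th power. As they are differences of conjugates of $P$, the point $P$ is inseparable over $L$. Since $[p]$ factors through Frobenius, the inseparable degree drops as well.
\end{proof}

If $P$ is not rigid and satisfies the hypothesis of Proposition~\ref{pmain}, then so does $pP$, and the conclusion for $pP$ implies that for $P$. By induction on $D$, \emph{we may therefore assume that $P$ is rigid.}

For $N$ prime to $p$, choose $Q=(Q_1,\dots,Q_r)$ with $NQ_i=P_i$. The field $L_N:=K_\infty(Q)$ does not depend on this choice, and it is preserved by every $\sigma_w$. We take $N$ so divisible that $[L_N(P):L_N]=D$. Let $Z_0$ be the closed point of $A$ defined by $(Q,P)$, and put $Z_j:=\Psi^j(Z_0)$. Then
\begin{equation}\label{degZ}
\deg Z_j\leq N^{2r}D .
\end{equation}

Let $T,U\geq4$ be powers of $4$, to be chosen later, and put
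\[
\LL:=\OO(T\cdot O)^{\boxtimes r}\boxtimes\OO(U\cdot O).
\]
The N\'eron functions define metrics $\|\cdot\|_w$ on the powers of $\LL$. At a place of good reduction, they are the metrics of the abelian scheme. We call a section $G$ \emph{integral at $w$} if $\|G\|_w\leq1$ everywhere. The height of $Z_j$ for $\LL$ is
\begin{equation}\label{htZ}
\hh_{\LL}(Z_j)=\ell^{2j}\Bigl(\frac{T}{N^2}\sum_{i=1}^r\hh(P_i)+U\hh(P)\Bigr).
\end{equation}

\subsection{The congruence}

\begin{Lemma}\label{congruence}
Let $Z,Z'$ be the points $Z_j,Z_{j+1}$ in either order, and let $w$ be a place above $s$. Let $G\in I_m(Z)$ be integral at $w$. Then, for every geometric point $z$ of $Z'$,
\[
-\log\|G(z)\|_w\geq\ell^{-1}\sqrt{\ell^j/p}\, .
\]
\end{Lemma}

\begin{proof}
Put $J:=\ell^j$ and $\lambda:=\lambda_w$. For a divisor $Y$ on $E$, we write $\lambda_Y(y):=\sum_{x\in Y}\lambda(y-x)$.

The geometric points of $Z_j$ and $Z_{j+1}$ are the points $J(Q',P')$ and $J\psi_w(Q',P')$, where $(Q',P')$ runs through the geometric points of $\sigma^{-j}Z_0$. Fix the pair that gives $z$. Then $Q'$ is rational over $L_N$, and $P'$ is rigid. Let $Y$ be the closed point of $E$ over $L_N$ defined by $P'$, and let $p^a$ be its inseparable degree. Put $Y':=\sigma_w^{-1}[\ell]_*Y$.

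Suppose first that $Z=Z_j$, and put $y:=\psi_w(P')\in Y'$. The divisors $Y$ and $Y'$ are defined over $k((t))$, and they have the same reduction by (\ref{samered}). Their local equations thus agree modulo $t$ up to a unit. Hence $\lambda_Y(y)\geq1$.

Each geometric point of $Y$ has multiplicity $p^a$. By the ultrametric inequality, it follows that $\lambda_Y(y+\zeta)\geq1$ whenever $\lambda(\zeta)\geq p^{-a}$. By (\ref{ptors}), this applies to at least $\min\{J,p^{\lfloor a/2\rfloor}\}$ points of $E[J](\Kb)$. Each of them has multiplicity $J$ in $[J]^*O$. Therefore
\[
\lambda_{[J]_*Y}(Jy)=\sum_{\zeta\in[J]^*O}\lambda_Y(y+\zeta)\geq J\min\{J,p^{\lfloor a/2\rfloor}\}.
\]

By rigidity, $[J]$ is injective on the geometric points of $Y$. So $[J]_*Y$ is $\mu$ times a closed point, with $\mu\leq\min\{J,p^a\}$. The integral section $G(JQ',\cdot)$ is defined over $L_N$ and vanishes at this closed point. Consequently,
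\[
-\log\|G(JQ',Jy)\|_w\geq\frac{J\min\{J,p^{\lfloor a/2\rfloor}\}}{\min\{J,p^a\}}\geq\sqrt{J/p}\, .
\]
The points $Q'$ and $\psi_w(Q')$ are rational over $k((t))$ and congruent modulo $t$. By (\ref{formal}), their multiples by $J$ are congruent modulo $t^J$. We may thus replace $JQ'$ by $J\psi_w(Q')$ and keep the bound $\sqrt{J/p}$.

If $Z=Z_{j+1}$, we exchange the roles of $Y$ and $Y'$. The only change is that now $\mu\leq\min\{\ell J,p^a\}$, which costs a factor of at most $\ell$.
\end{proof}

\subsection{Extrapolation}

\begin{Lemma}\label{extra}
For every $M\geq1$ there is a constant $j_0(M)$ with the following property. If $j\geq j_0(M)$ and $\hh_{\LL}(Z_{j+1})\leq1$, then $I_m(Z_j)=I_m(Z_{j+1})$ for all $m\leq M$.
\end{Lemma}

\begin{proof}
Let $Z,Z'$ be the two points in either order. We may assume that they are distinct. Let $b$ be the least power of $4$ with $b\geq M+n+1$, and put
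\[
H:=H(Z\cup Z';b),\qquad\Delta:=H-H(Z;b).
\]
Let $e$ be the integer part of the bound in Lemma~\ref{congruence}.

\begin{Claim}\label{degclaim}
There is a constant $C_1$ such that $e\Delta\leq(b+2C_1)H$.
\end{Claim}

Take a finite extension $F\subset K_\infty$ of $K$ over which $Z$, $Z'$ and the points of $E[bTU]$ are defined. Let $B_F$ be its curve, and put $n_F:=[F:K]$. The extension is tame, and it is unramified at the places of good reduction. So the genus $g_F$ of $B_F$ and the number of its bad places are $O(n_F)$.

We first construct a basis of small sections. Let $\nu^2$ be $bT$ or $bU$. For $y\in E[\nu]$, let $\vartheta_y$ be a section of $\OO(\nu^2\cdot O)$ over $F$ with divisor $[\nu]^*(y)$. The function $\vartheta_y/\vartheta_0$ transforms under $E[\nu]$ by the Weil pairing with $y$. Hence the $\vartheta_y$ form a basis. We have
\[
-\log\|\vartheta_y(z)\|_w=\lambda_w(\nu z-y)+c_w\geq c_w-n_w/24 ,
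\]
where $\int c_w=0$ by the product formula, and $c_w\in\ZZ$ at the good places. So the multiples of $\vartheta_y$ that are locally integral form a line bundle on $B_F$ of degree at least $-O(n_F)$. The same holds for the products of such sections, which form a basis of $H^0(A,\LL^b)$.

Choose $H$ members of this basis that are independent on $Z\cup Z'$. Let $\mathcal F$ be the direct sum of their line bundles. Then $\deg\mathcal F\geq-C_1n_FH$.

Let $\pi:B_Z\to B_F$ be the cover given by the residue field of $Z$. The elements of $\LL^b|_Z$ of norm at most $1$ form a line bundle $\mathcal M$ on $B_Z$, and $\deg\mathcal M\leq b\,n_F\deg\pi$. Every subsheaf of $\pi_*\mathcal M$ has slope at most
\[
\deg\mathcal M/\deg\pi+g_F .
\]
Otherwise, by Riemann--Roch, a twist of $\mathcal M$ of negative degree would have a non-zero section. We enlarge $C_1$ so that $g_F\leq C_1n_F$. We define $\pi'$ and $\mathcal M'$ for $Z'$ in the same way.

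The image of the evaluation map $\mathcal F\to\pi_*\mathcal M$ has rank $H-\Delta$. Its kernel has rank $\Delta$, and evaluation embeds it in $\pi'_*\mathcal M'$. By Lemma~\ref{congruence}, the kernel lands in the twist of $\pi'_*\mathcal M'$ by $-e$ times the fiber over $s$. This fiber has degree $n_F$. Comparing degrees, we get
\[
-C_1H\leq(H-\Delta)(b+C_1)+\Delta(b+C_1-e),
\]
which is the claim.

\medskip
We now choose $j_0(M)$ so large that the claim gives $\Delta<\frac12(n+1)^{-M}H$. This holds for both orders of the points, so that $H(Z';b)\geq H/2$. Suppose that some $G\in I_M(Z)$ does not vanish at $Z'$. Multiplying $G$ by sections of $\LL^{b-M}$ and using Lemma~\ref{hilb} (1), we obtain
\[
\Delta\geq H(Z';b-M)\geq(n+1)^{-M}H(Z';b)\geq\tfrac12(n+1)^{-M}H .
\]
This is a contradiction. Hence $I_M(Z_j)=I_M(Z_{j+1})$. The case $m<M$ follows by multiplying by a section that vanishes at neither point.
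\end{proof}

\subsection{An invariant subvariety}

We define integers $m_0,\dots,m_n$ depending only on $n$ and $\ell$. Put $m_0:=1$. Given $m_i$, choose $b_i\geq n\ell^2m_i+1$ such that
\begin{equation}\label{binom}
2\binom{b_i-n\ell^2m_i-1+d}{d}>\binom{b_i+d}{d}\qquad(0\leq d\leq n),
\end{equation}
and put $m_{i+1}:=\ell^2b_i$. Let $M:=m_n$ and $j_0:=j_0(M)$.

Next we choose $T$ and $U$. Take a constant $0<\delta\leq1$ with
\[
\ell^{2(j_0+n)}\,\delta\sum_i\hh(P_i)\leq\tfrac12 .
\]
We may assume $\delta N^2\geq4$. Let $T$ and $U$ be the powers of $4$ with
\[
\delta N^2/4<T\leq\delta N^2,\qquad(4/\delta)^rD<U\leq4(4/\delta)^rD .
\]
Finally we define $\epsilon$ by $4\ell^{2(j_0+n)}(4/\delta)^r\epsilon=\frac12$, and we assume that $D\hh(P)\leq\epsilon$.

By (\ref{htZ}), we have $\hh_{\LL}(Z_j)\leq1$ for $j\leq j_0+n$. So Lemma~\ref{extra} shows that, for $m\leq M$, the space $I_m:=I_m(Z_j)$ is the same for all $j$ with $j_0\leq j\leq j_0+n$. Let $X_m$ be its common zero set. The $X_m$ decrease with $m$. By (\ref{degZ}), we have $h^0(\LL)=T^rU>\deg Z_j$, so that $I_1\neq0$.

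\begin{Lemma}\label{invariant}
There is an irreducible closed subset $Y\subset X_1$ such that $\Psi(Y)=Y$ and $Z_j\in Y$ for some $j\leq j_0+n$.
\end{Lemma}

\begin{proof}
If $G\in I_m(Z_{j+1})$, then $[\ell]^*G^\sigma\in I_{\ell^2m}(Z_j)$. Hence
\begin{equation}\label{incl}
\Psi(X_{\ell^2m})\subset X_m\qquad(\ell^2m\leq M).
\end{equation}
Let $d_i$ be the largest dimension of a component of $X_{m_i}$ through $Z_{j_0+n-i}$. Since $[\ell]$ is finite, (\ref{incl}) gives $n-1\geq d_0\geq\dots\geq d_n\geq0$. So $d_i=d_{i+1}=:d$ for some $i<n$.

Put $j:=j_0+n-i-1$, $m:=\ell^2m_i$ and $b:=b_i$. Let $Y$ be a $d$-dimensional component of $X_{m_{i+1}}$ through $Z_j$, and put $Y':=\Psi(Y)$. Then $Y'$ has dimension $d$ and contains $Z_{j+1}$. By (\ref{incl}), both $Y$ and $Y'$ lie in $X_b\subset X_m$.

We have $X_m\subset X_{m_i}$ and $\Psi(X_m)\subset X_{m_i}$. So all components of $X_m$ through $Z_j$ or $Z_{j+1}$ have dimension at most $d$. Thus $Y$ and $Y'$ are components of $X_m$.

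The inclusions $I_b\subset I_b(Y\cup Y')\subset I_b(Y)\subset I_b(Z_j)=I_b$, and their analogues for $Y'$, show that
\[
H(Y\cup Y';b)=H(Y;b)=H(Y';b).
\]
If $Y\neq Y'$, then Lemma~\ref{hilb} (2) and (3) give
\[
\binom{b-nm-1+d}{d}(\deg_{\LL}Y+\deg_{\LL}Y')\leq\binom{b+d}{d}\min\{\deg_{\LL}Y,\deg_{\LL}Y'\}.
\]
This contradicts (\ref{binom}). Hence $Y=Y'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pmain}]
Let $Y$ and $j$ be as in Lemma~\ref{invariant}. The operation $\Psi$ multiplies the essential minimum of the height by $\ell^2$. So this minimum is zero on $Y$. The abelian variety $E^n$ is totally degenerate at the poles of $j(E)$. By Theorem~\ref{gubler}, the geometric components of $Y$ are torsion translates of abelian subvarieties.

The first $r$ coordinates of $Z_j$ are independent and $\operatorname{End}(E_{\Kb})=\ZZ$. Hence $Y$ projects onto $E^r$. Since $Y\neq A$, we conclude that $Y=\phi^{-1}(\Xi)$, where $\Xi$ is a closed torsion point of $E$ over $K_\infty$ and
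\[
\phi(z_1,\dots,z_n)=a_1z_1+\dots+a_nz_n,\qquad\gcd(a_1,\dots,a_n)=1,\qquad a_n\neq0 .
\]
The map $\phi$ is smooth, so the divisor $\phi^*\Xi$ is reduced. It is contained in the divisor of a non-zero element of $I_1$. Comparing degrees on the generic fiber over $E^r$, we find $a_n^2\deg\Xi\leq U$.

Let $p^i$ be the $p$-part of the order of $\Xi$. The field $K_\infty$ is unramified above $s$. Hence (\ref{ptors}) gives $\deg\Xi\geq p^{2i}/C_0$.

Since $\phi(Z_j)=\Xi$, we have $p^ia_n\ell^jP\in\Gamma^{(p)}$. Let $p^m$ be the $p$-part of $p^ia_n\ell^j$. Then $p^mP\in\Gamma^{(p)}$, and
\[
p^{2m}\leq C_0\,\ell^{2(j_0+n)}U\leq CD
\]
for a constant $C$.
\end{proof}

\section{Conclusions}\label{conclusions}

From now on $k$ has characteristic zero.

\subsection{Reduction modulo $p$}\label{reduction}

To prove Theorem~\ref{mainint}, we may replace $K$ by a finite extension. We may also replace $\Gamma_0$ by a subgroup of finite index, since this changes $\Gamma^{(p)}$ for only finitely many $p$. So we assume that $E$ is semistable and that $\Gamma_0$ is generated by independent points $P_1,\dots,P_r\in E(K)$.

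We spread out $B$, the surface $X_K$ and the sections $P_i$ over a finitely generated subring $R\subset k$ in which $6$ is invertible. After localizing $R$, we may assume the following.
\begin{itemize}
\item The curve and the surface are smooth and projective over $R$, with geometrically connected fibers.
\item The singular fibers lie over disjoint sections of the curve, and their types are constant.
\item On every fiber over $R$, the $j$-map is separable and the height pairing on $\Gamma_0$ is the same as in characteristic zero.
\end{itemize}
All but finitely many primes $p$ are the residue characteristic of a maximal ideal $\mathfrak m$ of $R$. We fix such a pair $(p,\mathfrak m)$. Proposition~\ref{pmain} applies to the reduction modulo $\mathfrak m$. From now on, $C$ denotes constants depending only on these data.

Let $\mathfrak o$ be a complete discrete valuation ring that dominates $R_{\mathfrak m}$ and has algebraically closed residue field. Suppose that $k$ is the algebraic closure of its fraction field. We mark objects on the special fiber with a tilde.

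For $N$ prime to $p$, let $F_N$ be the extension of $K$ generated by $[N]^{-1}\Gamma_0$. The corresponding cover of the curve over $\mathfrak o$ is Galois. It is \'etale away from the bad sections and tamely ramified along them. By Abhyankar's lemma \cite[Expos\'e XIII, \S 5]{SGA1}, it is smooth over $\mathfrak o$, and the bad sections lift to disjoint sections. Its special fiber is connected by Zariski's connectedness theorem. We draw two consequences.

First, reduction is an isomorphism $\Gamma^{(p)}\to\tilde\Gamma^{(p)}$ that preserves heights and degrees.

Second, $X_{F_N}$ is the generic fiber of a smooth projective surface over $\mathfrak o$ whose special fiber is $X_{\tilde F_N}$. This surface is obtained by resolving singularities $xy=t^e$ along sections. The components of the singular fibers, and the divisors $\Lambda$, correspond under specialization. By Tate's uniformization, the ramification index of $F_N$ at a bad place $w$ is at least $N/n_w$. Hence
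\begin{equation}\label{eps}
\varepsilon_{F_N}=\varepsilon_{\tilde F_N}\leq12\chi/N .
\end{equation}

\begin{Lemma}\label{sparse}
We have $\iota(z)\leq C\hh(z)$ for every non-zero $z\in\tilde\Gamma^{(p)}$.
\end{Lemma}

\begin{proof}
Let $N$ be the order of $z$ modulo $\tilde\Gamma_0$. If $Nz=0$, then (\ref{iota1}) and (\ref{iota2}) give $\iota(z)=0$. If $Nz\neq0$, then they give
\[
[\tilde K(z):\tilde K]\,\iota(z)\leq\iota(Nz)\leq\hh(Nz)+\chi/2\leq C\hh(Nz)=CN^2\hh(z),
\]
because $\hh$ is bounded away from zero on $\tilde\Gamma_0\setminus\{0\}$. Since reduction preserves degrees, we conclude by Lemma~\ref{kummer}.
\end{proof}

\subsection{Main result}

\begin{Theorem}[cf.\ Theorem~\ref{mainint}]\label{main}
Let $E$ be a non-isotrivial elliptic curve over $K$ and let $\Gamma_0\subset E(\Kb)$ be finitely generated. For all but finitely many primes $p$, there is a constant $c>0$ such that, with $L:=K(\Gamma^{(p)})$,
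\[
[L(P):L]\,\hh(P)\geq c\qquad\text{for all }P\in E(\Kb)\setminus\Gamma .
\]
\end{Theorem}

\begin{proof}
We keep the setting of \S~\ref{reduction}. Let $P\notin\Gamma$, and put
\[
D:=[L(P):L],\qquad h:=D\hh(P)>0 .
\]
We may assume that $h\leq192^{-2}$ and that $h\leq\epsilon$, where $\epsilon$ is given by Proposition~\ref{pmain}. Let $Z$ be the divisor of the conjugates of $P$ over $L$. Then $\deg Z=D$ and $\hh(Z)=h$.

The point $P$ involves only finitely many constants. Neither $D$ nor $h$ changes if we replace $k$ by another algebraically closed field containing them. Every finitely generated extension of the fraction field of $R$ has a discrete valuation ring dominating $R_{\mathfrak m}$. So we may assume that $k$ and $\mathfrak o$ are as in \S~\ref{reduction}, and that $Z$ is defined on the generic fiber of the model of $X_{F_N}$ for some $N$. The ring $\mathfrak o$ depends on $P$, but our constants do not depend on $\mathfrak o$.

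Below, $N$ tends to infinity through sufficiently divisible integers prime to $p$, while $P$ stays fixed. By (\ref{eps}), the error terms of Lemma~\ref{inter} and (\ref{disc}) are $o(1)$.

The specialization of $Z$ to $X_{\tilde F_N}$ is an effective divisor
\[
Z^{\mathrm{sp}}=\tilde Z+V_Z ,
\]
where $\tilde Z$ is horizontal and $V_Z$ is vertical. The divisor $\tilde Z$ has degree $D$, and its geometric points do not depend on $N$. Since intersection numbers are preserved by specialization, we have
\begin{equation}\label{split}
\hh(\tilde Z)+\Lambda\cdot V_Z=h+o(1).
\end{equation}
As $\Lambda\cdot V_Z\geq0$, it follows that $\hh(\tilde Z)\leq h$.

\medskip
We next construct a test divisor. Write $\tilde Z$ as a sum of closed points $Y$ over $\tilde L:=\tilde K(\tilde\Gamma^{(p)})$, with repetitions. Each of them satisfies $\hh(Y)\leq h\leq\epsilon$. By Proposition~\ref{pmain}, there are $m_Y\geq0$ and $R_Y\in\Gamma^{(p)}$ such that
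\begin{equation}\label{WY}
Y\leq\tilde W_Y:=[p^{m_Y}]^*(\tilde R_Y),\qquad p^{2m_Y}\leq C\deg Y .
\end{equation}

Call $Y$ and $Y'$ equivalent if their geometric points differ by points of $p$-power order. In each class, choose one member for which $m_Y$ is maximal. Let $\mathcal S$ be the set of the chosen members. In characteristic zero, we put
\[
W:=\sum_{Y\in\mathcal S}[p^{m_Y}]^*(R_Y).
\]
The geometric points of $W$ are distinct and lie in $\Gamma$. By (\ref{WY}), we have
\begin{equation}\label{Wsize}
\deg W\leq CD,\qquad\hh(W)\leq Ch .
\end{equation}
Its specialization is $W^{\mathrm{sp}}=\tilde W+V_W$, where $\tilde W=\sum_{Y\in\mathcal S}\tilde W_Y$ and $V_W$ is effective and vertical.

\begin{Claim}\label{horizontal}
We have $\tilde Z\cdot\tilde W\leq-\chi D+CDh+o(1)$.
\end{Claim}

Let $Y$ be one of the closed points of $\tilde Z$, and let $Y'\in\mathcal S$. Put $m:=m_Y$, $m':=m_{Y'}$ and
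\[
S(Y,Y'):=\sum_{x\in Y,\ y\in\tilde W_{Y'}}\iota(x-y).
\]

Suppose that $Y$ is equivalent to $Y'$, so that $m\leq m'$. For $x\in Y$, the point $p^{m'}x-\tilde R_{Y'}$ lies in $\tilde\Gamma^{(p)}$ and has $p$-power order. It is therefore zero. By (\ref{iota2}),
\[
S(Y,Y')=\iota(0)\deg Y=-\chi\deg Y .
\]

Suppose that $Y$ is not equivalent to $Y'$. For $x\in\tilde W_Y$ and $y\in\tilde W_{Y'}$, put $z:=p^{\max\{m,m'\}}(x-y)$. This is a non-zero element of $\tilde\Gamma^{(p)}$, independent of $x$ and $y$. All the terms $\iota(x-y)$ are non-negative, so we may enlarge $Y$ to $\tilde W_Y$. By (\ref{iota2}), Lemma~\ref{sparse} and (\ref{WY}), we get
\begin{align*}
S(Y,Y')&\leq p^{2\min\{m,m'\}}\iota(z)\leq Cp^{2m+2m'}\hh(x-y)\\
&\leq C\bigl(\hh(Y)\deg Y'+\hh(Y')\deg Y\bigr).
\end{align*}
We sum over $Y$ and $Y'$ and apply Lemma~\ref{inter}. This proves the claim.

\begin{Claim}\label{verticalclaim}
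We have $Z\cdot W\leq\tilde Z\cdot\tilde W+CDh^{1/4}+o(1)$.
\end{Claim}

The energy is preserved by specialization. So (\ref{disc}), applied in characteristic zero, and (\ref{Wsize}) give
\[
\En(Z^{\mathrm{sp}}),\ \En(W^{\mathrm{sp}})\leq CD+o(1).
\]
By (\ref{split}) and its analogue for $W$, we have
\[
\Lambda\cdot V_Z,\ \Lambda\cdot V_W\leq Ch+o(1).
\]
The divisor $Z^{\mathrm{sp}}$ has non-negative degree on every vertical curve, because the horizontal divisor $Z$ does. The same holds for $\tilde Z=Z^{\mathrm{sp}}-V_Z$, and likewise for $W^{\mathrm{sp}}$ and $\tilde W$. Proposition~\ref{vertical} with $\theta=h^{-1/2}$ now gives
\[
-V_Z^2,\ -V_W^2\leq CDh^{1/2}+o(1).
\]
We have
\[
Z\cdot W-\tilde Z\cdot\tilde W=V_Z\cdot W^{\mathrm{sp}}+V_W\cdot Z^{\mathrm{sp}}-V_Z\cdot V_W .
\]
By (\ref{CS}), each of the first two terms is at most $CDh^{1/4}+o(1)$. By the Cauchy--Schwarz inequality, the last term is at most $CDh^{1/2}+o(1)$. This proves the claim.

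\medskip
Since $P\notin\Gamma$, the effective divisors $Z$ and $W$ have no common component. Hence $Z\cdot W\geq0$. We combine the two claims and let $N$ tend to infinity. This gives
\[
0\leq-\chi D+CDh^{1/4} ,
\]
that is, $h\geq(\chi/C)^4$. The theorem is proved.
\end{proof}

\subsection{Further results}

For $P\in E(\Kb)$, we put $\hh_\Gamma(P):=\inf_{R\in\Gamma}\hh(P+R)$.

\begin{Corollary}\label{cor}
Let $E$ and $\Gamma_0$ be as in Theorem~\ref{main}. Let $S$ be a set of primes with infinite complement. Let $L$ be the field generated over $K$ by the groups $[N]^{-1}\Gamma_0$, where $N$ runs through the positive integers whose prime factors lie in $S$. Then there is a constant $c>0$ such that
\[
\hh_\Gamma(P)\geq\frac{c}{[L(P):L]}\qquad\text{for all }P\in E(\Kb)\setminus\Gamma .
\]
In particular, there is a constant $c>0$ with $\hh(P)\geq c\,[K(P):K]^{-1}$ for all non-torsion $P\in E(\Kb)$.
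\end{Corollary}

\begin{proof}
Choose a prime $p\notin S$ to which Theorem~\ref{main} applies. Then $L\subset K(\Gamma^{(p)})$. For $R\in\Gamma^{(p)}$, the degree of $P+R$ over $K(\Gamma^{(p)})$ is at most $[L(P):L]$. So Theorem~\ref{main} gives $\hh(P+R)\geq c\,[L(P):L]^{-1}$. The image of $\Gamma^{(p)}$ is dense in $\Gamma_0\otimes\RR$, and the first assertion follows. The second is the case $\Gamma_0=0$ and $S=\emptyset$.
\end{proof}

\end{document}
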